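\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\fw}{\mathfrak w}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\notion}[1]{\textbf{\textit{#1}}}

\title{Absence of mesoscopic loops in the Heisenberg antiferromagnet\\ and related loop models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

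\begin{abstract}
We study the random loop model with crosses and double bars on the $d$-dimensional torus, which represents the quantum Heisenberg and XY models. Goldschmidt, Ueltschi, and Windridge conjectured that loops which are long but not macroscopic fill a vanishing fraction of the volume. We prove this for $d\ge3$, at every temperature, in the reflection positive range of parameters. This range contains the spin-$\frac12$ antiferromagnet and XY model. The main step is a quenched limit theorem which holds for all parameters, including the ferromagnet and the interchange process. Given the infinite volume limit, two points at equal heights on distinct infinite loops lie on the same loop of the torus with an explicit deterministic probability. In particular, infinite loops occur if and only if there is long-range order.
\end{abstract}

\section{Introduction}

Random loops are one of the main probabilistic tools in the study of quantum spin systems. T\'oth \cite{Tot93} represented the Heisenberg ferromagnet by a weighted interchange process, and Aizenman and Nachtergaele \cite{AN94} found a similar representation of the antiferromagnet. Ueltschi \cite{Uel13} placed both in one family, in which spin correlations are probabilities that two points lie on the same loop.

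There are two natural ways to detect a phase transition in these models. As in percolation, one can pass to infinite volume and look for \notion{infinite loops}. Alternatively, one can stay in a large box and look for \notion{macroscopic loops}, whose length is comparable to the volume. The second notion is the one that corresponds to a macroscopic magnetization. The two differ by the \notion{mesoscopic loops}, whose length diverges but is negligible compared to the volume.

Goldschmidt, Ueltschi, and Windridge \cite{GUW11} conjectured that mesoscopic loops carry no mass in dimensions $d\ge 3$; see also \cite[Conjecture~1]{Uel17}. Results of this kind are known on the complete graph and for the ideal Bose gas. On the torus, reflection positivity gives a lower bound on the mass of macroscopic loops at low temperature, but that bound says nothing about the rest of the volume. Section~\ref{subsec:related} reviews these works.

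In this paper we prove that there are no mesoscopic loops in the reflection positive models, at any temperature (Theorem~\ref{thm:main}). Our use of local flips in a fixed environment is inspired by the work of Holden and Sun \cite{HS23} on the Cardy embedding. They flip pivotal points in order to show that large percolation loops are asymptotically independent of the random planar map that carries them.

\subsection{The random loop model}\label{subsec:model}

Fix $d\ge2$, $\beta>0$, $\theta>0$, and $u\in[0,1]$. Throughout, $L$ is an even integer. Let $\Lambda_L=(\Z/L\Z)^d$ and $\T=\R/\beta\Z$. We view $\Lambda_L\times\T$ as a union of vertical circles, with total length $N:=\beta L^d$, and write $o=(0,0)$.

A \notion{link} consists of an edge of $\Lambda_L$, a time in $\T$, and a type, which is \emph{cross} or \emph{bar}. Let $\nu$ be the measure on links which, on each edge, equals $u\,dt$ for crosses and $(1-u)\,dt$ for bars. A finite set $\omega$ of links defines \emph{trajectories} as follows. We move vertically at unit speed. On meeting a link we jump to the other endpoint of its edge, keeping our direction at a cross and reversing it at a bar. The trajectories partition $\Lambda_L\times\T$ into \notion{loops}, up to finitely many points. Let $\ell(\omega)$ be the number of loops. The \notion{random loop model} is the probability measure
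\[
\P_L(d\omega)\propto\theta^{\ell(\omega)}\,\mathbf Q(d\omega),
\]
where $\mathbf Q$ is the law of a Poisson process with intensity $\nu$. We write $\gamma(p)$ for the loop through $p$, $|\gamma|$ for the vertical length of $\gamma$, and $p\lra q$ for the event $\gamma(p)=\gamma(q)$.

When $\theta=2$, the values $u=0$, $\frac12$, and $1$ correspond to the spin-$\frac12$ Heisenberg antiferromagnet, XY model, and Heisenberg ferromagnet, respectively. Up to the staggered sign in the antiferromagnet, the spin correlation between $x$ and $y$ in a direction of ordering is $\frac14\P_L[(x,0)\lra(y,0)]$; see \cite{Uel13}. The case $\theta=u=1$ is the interchange process.

A function of $\omega$ is \emph{local} if it is measurable and depends only on the links over a fixed finite set of edges. We say that $\P_L$ \notion{converges locally} to a law $\P$ on link configurations over $\Z^d$ if $\E_L[g]\to\E[g]$ for every bounded local $g$. Any sequence of values of $L$ tending to infinity has a subsequence along which this holds (Section~\ref{subsec:local}). Under $\P$, a trajectory which never closes is called an infinite loop.

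\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $d\ge3$, $\theta\in\{2,3,\dots\}$, $u\in[0,\frac12]$, and $\beta>0$. Then
\begin{equation}\label{eq:main}
\lim_{K\to\infty}\limsup_{L\to\infty}\P_L\big[K\le|\gamma(o)|\le N/K\big]=0.
\end{equation}
\end{theorem}

By translation invariance, the probability in \eqref{eq:main} is the expected fraction of the volume covered by loops with length in $[K,N/K]$. Hence, along any locally convergent sequence, the expected mass of the macroscopic loops is asymptotically equal to the density $\P[|\gamma(o)|=\infty]$ of the infinite loops.

The restrictions on $d$, $\theta$, and $u$ enter only through one property of the two-point function. For $R\le L$ let $B_R=\{0,\dots,R-1\}^d$, and let $\kappa_L(R)$ be the average of $\P_L[p\lra q]$ over $p,q\in B_R\times\T$.

\begin{theorem}\label{thm:criterion}
Let $d\ge2$, $\theta>0$, $u\in[0,1]$, and $\beta>0$. Then \eqref{eq:main} holds provided that
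\begin{equation}\label{eq:flat}
\lim_{R\to\infty}\limsup_{L\to\infty}\big(\kappa_L(R)-\kappa_L(L)\big)=0.
\end{equation}
\end{theorem}

\begin{remark}[Concentration of the macroscopic mass]\label{rmk:conc}
Conjecture~1 of \cite{Uel17} also asserts that the total mass of the macroscopic loops has a deterministic limit. We do not prove this part unconditionally. It follows from \eqref{eq:main} if $\P_L$ converges locally to a law which is ergodic under $\Z^d$-translations. Indeed, the fraction of the volume in loops of length at most $K$ is an average of block averages, so it then converges in probability to $\P[|\gamma(o)|\le K]$.
\end{remark}

\subsection{A quenched limit for connections through infinity}

Two loops which are infinite and distinct in the local limit may be parts of a single loop of the torus. A priori, the chance of this could depend on the local picture, and it could be small for points that are far apart. The next theorem shows that neither happens. Set
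\[
\vartheta:=\theta\quad\text{if }u\in\{0,1\},\qquad\qquad\vartheta:=\theta/2\quad\text{if }0<u<1.
\]
Let $F_\infty(p,q)$ be the event that $\gamma(p)$ and $\gamma(q)$ are infinite and distinct.

\begin{theorem}\label{thm:quenched}
Let $d\ge2$, $\theta>0$, $u\in[0,1]$, and $\beta>0$. Suppose that $\P_L$ converges locally to $\P$ along a sequence. Let $p=(x,0)$ and $q=(y,0)$ with $x\ne y$. Then along this sequence, for every bounded local $g$,
\[
\lim_{L\to\infty}\E_L[g;\,p\lra q]=\E[g;\,p\lra q]+\frac1{1+\vartheta}\,\E[g;\,F_\infty(p,q)].
\]
\end{theorem}

This is a \notion{quenched} statement: since $g$ is arbitrary, $1/(1+\vartheta)$ is the conditional probability of a connection given the entire limiting configuration. As a first consequence, infinite loops are equivalent to long-range order.

\begin{corollary}\label{cor:LRO}
In the setting of Theorem~\ref{thm:quenched}, let $\eta=\P[|\gamma(o)|=\infty]$, and let $\sigma_R$ be the average of $\lim_L\P_L[(x,0)\lra(y,0)]$ over $x,y\in B_R$. Then
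\[
\frac{\eta^2}{1+\vartheta}\le\liminf_{R\to\infty}\sigma_R\le\limsup_{R\to\infty}\sigma_R\le\eta.
\]
\end{corollary}

The same proof identifies the Gibbs property of the limit: only finite loops carry the weight $\theta$. Let $\Delta(\omega,z)$ be the change in the number of finite loops when the link $z$ is added to $\omega$.

\begin{corollary}\label{cor:Gibbs}
In the setting of Theorem~\ref{thm:quenched}, let $g(\omega,z)$ be bounded and local in $\omega$, and suppose that it vanishes unless the edge of $z$ is in a fixed finite set. Then
\[
\E\sum_{z\in\omega}g(\omega\setminus\{z\},z)=\int\E\big[\theta^{\Delta(\omega,z)}g(\omega,z)\big]\,\nu(dz).
\]
\end{corollary}

\subsection{Outline of the proof}

Holden and Sun \cite{HS23} obtain their quenched result in three steps. They hold the environment fixed and flip pivotal points, each flip merging or splitting loops. They introduce a cutoff which allows a flip only if all the loops involved are large. Finally they remove the cutoff and use the mixing of the flips to separate the large loops from the environment. Our switches and cutoff resemble their first two steps. Their mixing input comes from planar dynamical percolation and has no counterpart here; our proof rests on an entropy estimate.

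\subsubsection{Switches}
A link placed directly between $p$ and $q$ would merge or split the loops through these points. Its effect can be reproduced by a fixed pattern of nearest-neighbor links, which we call a switch. Comparing the two states of one switch is of little use, since the cost of the pattern grows rapidly with $|x-y|$. We therefore place a switch at each point of a sparse grid, and regard everything except their states as the environment.

\subsubsection{The cutoff dynamics}
We update only those switches which lie on no short loop, whatever the states are. The number of loops passing through these switches is then much smaller than the number of grid points. Mark the loops at random, and consider the switches both of whose strands are marked. Their states can be changed without changing the marked set. Since there are few loops, the conditional law of these states has a small entropy per grid point relative to a product measure. It follows that, on average over the grid, the state of a switch is nearly uncorrelated with the event that its two strands are on one loop. The cost of the pattern cancels from the resulting identity. What remains says that, between long strands, merging is $\theta$ times as likely as splitting (Proposition~\ref{prop:key}).

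\subsubsection{Excluding mesoscopic loops}
This identity survives when we restrict to loops whose total length is at most $\eps N$. So if mesoscopic loops had positive mass, two points on such loops would be connected with probability bounded below, uniformly in their distance. A mesoscopic loop would then have positive density in a large fixed box and negligible density in the torus. This is incompatible with \eqref{eq:flat}, which in turn follows from the infrared bound.

\subsection{Related works and outlook}\label{subsec:related}

Schramm \cite{Sch05} proved that on the complete graph the macroscopic cycles of the interchange process fill the giant component. This was extended to $0<u<1$ in \cite{BKLM19}. For the ideal Bose gas and annealed spatial permutations, the mass of the macroscopic cycles was identified in \cite{Sut02,BU11}. Macroscopic loops are also known to exist on Hamming graphs \cite{AKM21} and on sparse random graphs \cite{Pou22,Kli26}.

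The closest earlier work on the torus is \cite{Uel13}, which proves the infrared bound that we use, following \cite{DLS78,KLS88}. These papers show that macroscopic loops occur at large $\beta$ for a range of parameters which includes $\theta=2$, $u\in\{0,\frac12\}$, $d\ge3$. The range was enlarged in \cite{BKN25}. Without reflection positivity, Elboim and Sly \cite{ES22} constructed infinite cycles in the interchange process for $d\ge5$ and large $\beta$. The recent preprints \cite{OAI26a,OAI26b} treat the ferromagnet at low temperature. They prove spontaneous magnetization for $d\ge3$, and show for $d=3$ that the magnetization on the torus has the same magnitude. The latter is a spin counterpart of \eqref{eq:main}, for parameters not covered by Theorem~\ref{thm:main}.

The constant $1/(1+\vartheta)$ was predicted by the split-merge heuristic \cite{GUW11,Uel17}, which goes back to Aldous and Schramm, and by field theory \cite{NCSOS13}. Related predictions were verified in \cite{BU20} for a loop representation of the classical XY model. In spirit, Theorem~\ref{thm:quenched} is an indistinguishability theorem like that of Lyons and Schramm \cite{LS99}. Our comparison of a centered sum over pivotal locations with the number of large components is reminiscent of Aizenman, Kesten, and Newman \cite{AKN87}.

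Two questions are left open by this paper. One is to prove \eqref{eq:flat} for $u>\frac12$ or for general $\theta$. The other is the ergodicity of the local limit, which appears in Remark~\ref{rmk:conc}.

\subsection*{Structure of the paper}
Section~\ref{sec:pre} collects basic estimates and states the infrared bound. In Section~\ref{sec:switch} we prove the identity between merging and splitting, assuming three lemmas. Section~\ref{sec:main} deduces the results stated above. The lemmas are proved in Sections~\ref{sec:words} and~\ref{sec:cutoff}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notations}\label{subsec:notation}

\noindent{\bf Long links.} Let $p=(x,t)$ and $q=(y,t)$ with $x\ne y$. We may join $p$ and $q$ by a \emph{long link} of either type, which acts on trajectories like an ordinary link. If $p\nlra q$, either type merges $\gamma(p)$ and $\gamma(q)$. If $p\lra q$ and the loop passes the two points in the same vertical direction, then a cross splits it in two and a bar leaves one loop. If the directions are opposite, the types exchange roles. Let $S_\iota(p,q)$ be the event that a long link of type $\iota$ splits a loop. In particular, adding any link changes $\ell$ by at most one.

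\medskip\noindent{\bf Admissible types.} If $0<u<1$, we call both types \emph{admissible}. If $u=1$, only the cross is admissible. If $u=0$, the admissible type is the cross when $x$ and $y$ have the same parity, and the bar otherwise. The direction is constant along a trajectory when $u=1$, and the product of the direction and the parity is constant when $u=0$. Therefore
\begin{equation}\label{eq:adm}
\{p\lra q\}\text{ is a.s.\ the disjoint union of the events }S_\iota(p,q)\text{ over the }\theta/\vartheta\text{ admissible types.}
\end{equation}

\medskip\noindent{\bf Long strands.} Let $F_K(p,q)$ be the event that none of the four trajectories of duration $K$ started upwards or downwards from $p$ or $q$ returns to $\{p,q\}$. Equivalently, cutting $\gamma(p)\cup\gamma(q)$ at $p$ and $q$ leaves two pieces of length greater than $K$. In infinite volume, $F_K$ decreases to $F_\infty$. On the torus we set $\lambda(p,q):=|\gamma(p)\cup\gamma(q)|/N$.

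\subsection{Local estimates}\label{subsec:local}

Let $\Theta=\max(\theta,\theta^{-1})$. The multivariate Mecke formula \cite[Chapter~4]{LP17} gives, for nonnegative $h$ and $\mathbf z=(z_1,\dots,z_r)$,
\begin{equation}\label{eq:Mecke}
\E_L\sum_{z_1,\dots,z_r\in\omega\text{ distinct}}h(\omega\setminus\mathbf z,\mathbf z)=\int\E_L\big[\theta^{\ell(\omega\cup\mathbf z)-\ell(\omega)}h(\omega,\mathbf z)\big]\,\nu^{\otimes r}(d\mathbf z).
\end{equation}
In particular, the $r$th factorial moment measure of $\omega$ is at most $\Theta^r\nu^{\otimes r}$.

Let $D$ be a measurable set of links. Given $\omega\setminus D$, the law of $\omega\cap D$ has density $\theta^{\ell(\omega)-\ell(\omega\setminus D)}/Z$ with respect to the Poisson law, where $Z\ge e^{-(1-1/\Theta)\nu(D)}$. Hence this density is at most $\Theta^{\#(\omega\cap D)}e^{\nu(D)}$, and
\begin{equation}\label{eq:empty}
\P_L[\omega\cap D=\emptyset]\le e^{-\nu(D)/\Theta}.
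\end{equation}
The bound on the density is integrable and does not depend on $L$. Weak compactness in $L^1$ and a diagonal argument give the locally convergent subsequences mentioned in Section~\ref{subsec:model}. Every local limit is translation invariant in space and time.

\begin{lemma}\label{lem:speed}
Under $\P_L$, or under a local limit, the probability that some trajectory of duration $K$ started in $\{x\}\times\T$ reaches graph distance $r$ from $x$ is at most $\beta(2d\Theta)^r(2K)^{r-1}/(r-1)!$.
\end{lemma}
\begin{proof}
Erase the cycles from the spatial projection of such a trajectory. We obtain a self-avoiding path of $r$ edges from $x$ which carry links at times $t_1,\dots,t_r$ with $\sum_i\operatorname{dist}_\T(t_i,t_{i+1})\le K$. There are at most $(2d)^r$ paths, and the set of possible times has volume at most $\beta(2K)^{r-1}/(r-1)!$. Now apply \eqref{eq:Mecke}. The event is local, so the bound passes to the limit.
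\end{proof}

Call a function \emph{quasi-local} if it is determined by the links in a bounded region together with the trajectories of a fixed duration started in that region. By Lemma~\ref{lem:speed}, local convergence implies $\E_L[g]\to\E[g]$ for all bounded quasi-local $g$.

\subsection{The infrared bound}

For $\xi\in(2\pi/L)\Z^d\cap(-\pi,\pi]^d$, let
\[
\widehat\kappa_L(\xi):=\sum_{x\in\Lambda_L}e^{-i\xi\cdot x}\int_0^\beta\P_L[o\lra(x,t)]\,dt.
\]
Up to a constant factor, this is the Fourier transform of the Duhamel two-point function of the spin system.

\begin{theorem}[{\cite[Section~5]{Uel13}}]\label{thm:IR}
Let $\theta\in\{2,3,\dots\}$ and $u\in[0,\frac12]$. There is $C=C(d,\theta,u,\beta)<\infty$ such that $\widehat\kappa_L(\xi)\le C|\xi|^{-2}$ for all even $L$ and all $\xi\ne0$.
\end{theorem}

\section{A switching dynamics on the torus}\label{sec:switch}

All of our results are consequences of the following proposition. We prove it here assuming Lemmas~\ref{lem:words}, \ref{lem:mixing}, and~\ref{lem:cutoff}.

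\begin{proposition}\label{prop:key}
In the setting of Theorem~\ref{thm:quenched}, let $\iota$ be an admissible type and let $f:[0,1]\to[0,1]$ be Lipschitz. Then
\[
\lim_{K\to\infty}\limsup_{L\to\infty}\Big|\E_L\Big[g\,f(\lambda(p,q))\big(\theta\1_{S_\iota(p,q)}-\1_{p\nlra q}\big);\,F_K(p,q)\Big]\Big|=0.
\]
\end{proposition}

We may assume that $x=0$ and $|g|\le1$. In this section and in Section~\ref{sec:cutoff}, limits in $L$ are taken along the locally convergent sequence.

\subsection{Switches}

A \emph{word} is a finite sequence of nearest-neighbor edges of $\Z^d$, each with a type. Suppose that its edges lie in a finite set $U$, and place the corresponding links at increasing times in an interval $I$. The trajectories in $U\times I$ then pair up the $2|U|$ points at the bottom and the top. Two sequences of links, possibly containing long links, are called \emph{equivalent} if they induce the same pairing and neither creates a closed loop in $U\times I$.

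\begin{lemma}\label{lem:words}
Let $z_*$ be a long link of admissible type $\iota$ between $0$ and $y$.
\begin{enumerate}
\item[(a)] If $u>0$, there is a word $\fw$, using only types of positive intensity, which is equivalent to $z_*$.
\item[(b)] If $u=0$ and $e$ is an edge disjoint from $\{0,y\}$, there is a word $\fw_e$ of bars such that a bar on $e$ followed by $\fw_e$ is equivalent to a bar on $e$ followed by $z_*$.
\end{enumerate}
\end{lemma}

Fix $\alpha\in(0,1)$. All of the following choices are uniform in large $L$. By \eqref{eq:Mecke}, choose $\tau_0\in(0,\beta/2)$ so that, with probability at least $1-\alpha/3$, no link touches $\{0,y\}$ during $[0,\tau_0]$. If $u>0$, set $t_0=0$ and let $\fw$ be as in (a). If $u=0$, use \eqref{eq:empty} to choose a finite set $E_0$ of edges disjoint from $\{0,y\}$ which carries a bar during $(0,\tau_0)$ with probability at least $1-\alpha/3$. In that case let $t_0$ be the time of the first such bar, let $e$ be its edge, and set $\fw=\fw_e$.

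Let $U$ be a finite set of sites containing $0$, $y$, and the endpoints of all edges in $E_0$ and in the possible words. The \emph{slab} at $0$ is $U\times(t_0,t_0+\tau)$. Here $\tau\in(0,\tau_0)$ is so small that the probability that $t_0$ exists and some link touches the slab is at most $\alpha/3$. This is possible by \eqref{eq:Mecke} with $r\le2$.

\begin{definition}[Switch]
The switch at $0$ is \notion{armed} if $t_0$ exists, no link touches $\{0,y\}$ during $[0,t_0]$, and one of the following holds:
\begin{itemize}
\item no link touches the slab (the switch is in \notion{state $0$});
\item the links touching the slab, in the order of their times, form exactly the word $\fw$ (\notion{state $1$}).
\end{itemize}
The switch at $v\in\Lambda_L$, its slab, and its time $t_v$ are defined by spatial translation.
\end{definition}

By construction,
\begin{equation}\label{eq:armed}
\P_L[\text{the switch at $v$ is armed and in state }0]\ge1-\alpha.
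\end{equation}
We write $p_v=(v,0)$, $q_v=(v+y,0)$, $S_v=S_\iota(p_v,q_v)$, and $D_v=\{p_v\nlra q_v\}$. Constants $c,C>0$ may depend on $d,\beta,\theta,u,y,\iota,\alpha$, but on nothing else.

\subsection{The environment and the cutoff}

Let $M>\operatorname{diam}U+1$ be an integer and let $L\ge 2M$. Consider the grid $W=(M\Z)^d\cap[0,L-M]^d$. Its cardinality $n$ satisfies $(L/2M)^d\le n\le(L/M)^d$. No edge touches two of the sets $U+v$ with $v\in W$.

Let $A\subset W$ be the set of armed switches and let $s=(s_v)_{v\in A}$ be their states. From now on, a slab means the slab of a switch in $A$. Let $\omega^\circ$ be obtained from $\omega$ by erasing the words in these slabs. For each switch in state $1$, record the times of the erased links. For each switch in state $0$, independently sample uniform increasing times in its slab, one for each letter of its word. The \notion{environment} $\cG$ is the $\sigma$-algebra generated by $\omega^\circ$ and all these times. It determines $A$, the slabs, and the words. It also determines a configuration $\omega(s')$ for each $s'\in\{0,1\}^A$, and $\omega=\omega(s)$.

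If the word at $v$ has $i$ crosses and $j$ bars, set $w_v=u^i(1-u)^j\tau^{i+j}/(i+j)!$. There are finitely many possible words, so $c\le w_v\le C$.

\begin{lemma}\label{lem:law}
The conditional law of $s$ given $\cG$ is
\[
\pi(s)\propto\theta^{\ell(\omega(s))}\prod_{v\in A}w_v^{s_v}.
\]
\end{lemma}
\begin{proof}
Fix $B\subset W$. Inserting or erasing the word at $v$ changes neither $t_v$ nor the choice of word, and it does not affect the other switches of $W$. So each configuration whose set of switches in state $1$ is $B$ arises in exactly one way by inserting words into a configuration $\omega^\circ$ in which the switches of $B$ are armed and no switch of $W$ is in state $1$. By the Mecke formula, the restriction of $\mathbf Q$ to these configurations is $\mathbf Q(d\omega^\circ)$ times, for each $v\in B$, the uniform law of the times multiplied by $w_v$. It remains to add the sampled times for $v\in A\setminus B$ and to multiply by $\theta^{\ell}$.
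\end{proof}

It is convenient to replace the words by long links. Cut the loops of $\omega^\circ$ at $(v,t_v)$ and $(v+y,t_v)$ for all $v\in A$, and call the resulting arcs \emph{wires}. Four wire ends meet at each $v\in A$. Let $\omega^\sharp(s)$ be $\omega^\circ$ with a long link of type $\iota$ between these two points for each $v$ with $s_v=1$. Thus $s_v$ selects one of two pairings of the four wire ends at $v$.

By Lemma~\ref{lem:words}, the loops of $\omega(s)$ and $\omega^\sharp(s)$ are in bijection. Outside the slabs, corresponding loops traverse the same arcs, in the same order and with the same directions. We say that a loop of $\omega^\sharp(s)$, or the corresponding loop of $\omega(s)$, \emph{uses} $v$ if it contains a wire end at $v$. Let $\lambda^\sharp_v$ be the total length of the loops of $\omega^\sharp(s)$ that use $v$, divided by $N$. It does not depend on $s_v$. Since the slabs have total length at most $n\beta|U|$,
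\begin{equation}\label{eq:length}
|\lambda_v^\sharp-\lambda(p_v,q_v)|\le|U|M^{-d}\qquad\text{if }v\in A\text{ and }s_v=0.
\end{equation}

\begin{definition}[Good switch]\label{def:good}
Fix an integer $k\ge2$. A loop is \emph{short} if its length is less than $kM^d$ and it meets fewer than $k$ slabs. A switch $v\in A$ is \notion{good} if there is no $s'\in\{0,1\}^A$ such that a short loop of $\omega(s')$ uses $v$. Let $G$ be the set of good switches.
\end{definition}

Good switches play the role of the macroscopic pivotal points of \cite{HS23}. The set $G$ is $\cG$-measurable, so resampling the good switches according to $\pi$ is a stationary dynamics which fixes the environment. We will only need its equilibrium. The first lemma below expresses that these updates mix the loops. The second one allows us to remove the cutoff.

\begin{lemma}\label{lem:mixing}
For all $\cG$-measurable random variables $g_v\in[-1,1]$ and all measurable $f:[0,1]\to[0,1]$,
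\[
\Big|\sum_{v\in W}\E_L\Big[g_vf(\lambda_v^\sharp)\big(\theta\1_{S_v}-\1_{D_v}\big);\ v\in G,\ s_v=0\Big]\Big|\le\frac{Cn}{\sqrt k}.
\]
\end{lemma}

\begin{lemma}\label{lem:cutoff}
Let $\mathcal E_v$ be the event that $v\in A$, $s_v=0$, $S_v\cup D_v$ occurs, and exactly one of $\{v\in G\}$ and $F_K(p_v,q_v)$ occurs. For each fixed $k$,
\[
\lim_{K\to\infty}\limsup_{M\to\infty}\limsup_{L\to\infty}\max_{v\in W}\P_L[\mathcal E_v]=0.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $I_{K,L}$ be the expectation in the proposition. Let $g_v$ be the value of $g$ at $\omega^\circ$ translated by $-v$. If $M$ is large, $v\in A$, and $s_v=0$, this is also the value of $g$ at $\omega$ translated by $-v$. By translation invariance, \eqref{eq:armed}, and \eqref{eq:length}, the term indexed by $v$ in Lemma~\ref{lem:mixing} differs from $I_{K,L}$ by at most
\[
(1+\theta)\big(\alpha+\P_L[\mathcal E_v]+\operatorname{Lip}(f)|U|M^{-d}\big).
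\]
Average over $v\in W$, and let $L$, $M$, and $K$ tend to infinity in this order. Lemmas~\ref{lem:mixing} and~\ref{lem:cutoff} give
\[
\limsup_{K\to\infty}\limsup_{L\to\infty}|I_{K,L}|\le(1+\theta)\alpha+Ck^{-1/2}.
\]
The left side depends on neither $k$ nor $\alpha$. We conclude by sending $k\to\infty$ and then $\alpha\to0$.
\end{proof}

\section{Long-range order and absence of mesoscopic loops}\label{sec:main}

Summing Proposition~\ref{prop:key} over the admissible types and using \eqref{eq:adm}, we obtain
\begin{equation}\label{eq:summed}
\lim_{K\to\infty}\limsup_{L\to\infty}\Big|\E_L\Big[g\,f(\lambda(p,q))\big(\vartheta\1_{p\lra q}-\1_{p\nlra q}\big);\,F_K(p,q)\Big]\Big|=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:quenched}]
The event $\{p\lra q\}\setminus F_K$ says that a trajectory of duration at most $K$ joins $p$ to $q$. Both this event and $F_K$ are quasi-local. Hence, as $L\to\infty$ and then $K\to\infty$,
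\[
\E_L[g;\,p\lra q,\,F_K^c]\to\E[g;\,p\lra q]\qquad\text{and}\qquad\E_L[g;\,F_K]\to\E[g;\,F_\infty].
\]
By \eqref{eq:summed} with $f=1$, the difference $(1+\vartheta)\E_L[g;\,p\lra q,\,F_K]-\E_L[g;\,F_K]$ vanishes in the same limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LRO}]
By Theorem~\ref{thm:quenched}, $\lim_L\P_L[p\lra q]$ is at least $(1+\vartheta)^{-1}\P[|\gamma(p)|=|\gamma(q)|=\infty]$. By the Cauchy--Schwarz inequality, the average of the last probability over $x,y\in B_R$ is at least $\eta^2$. The same limit is at most $\eta+\P[p\lra q,\,|\gamma(p)|<\infty]$, and the second term tends to $0$ as $|x-y|\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Gibbs}]
We pass to the limit in \eqref{eq:Mecke} with $r=1$. The left side converges by the density bound of Section~\ref{subsec:local}. On the right side, fix a link $z$ whose type $\iota$ has positive intensity, and let $p,q$ be its endpoints. Then $\iota$ is admissible. On $F_K(p,q)^c$, the change in $\ell$ is determined by the trajectories of duration $K$ from $p$ and $q$, by the same rule that gives $\Delta(\omega,z)$ in infinite volume. On $F_K(p,q)$ we use the identity
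\[
\theta^{\ell(\omega\cup\{z\})-\ell(\omega)}=1+(1-\theta^{-1})\big(\theta\1_{S_\iota(p,q)}-\1_{p\nlra q}\big).
\]
By Proposition~\ref{prop:key} and time translation invariance, the second term does not contribute as $L\to\infty$ and then $K\to\infty$. Since $\Delta(\omega,z)=0$ on $F_\infty(p,q)$, dominated convergence in $z$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that \eqref{eq:main} fails. Then there are $b>0$, a sequence $L\to\infty$, and numbers $K_L\to\infty$ such that the events
\[
\mathcal M_x:=\{K_L\le|\gamma(x,0)|\le N/K_L\}
\]
have probability at least $b$. After passing to a subsequence, we may assume that $\P_L$ converges locally.

Fix $\eps\in(0,\frac12)$, and let $T(p,q)$ be the event that $p\lra q$ and $|\gamma(p)|\le2\eps N$. Take a Lipschitz $f:[0,1]\to[0,1]$ with $f=1$ on $[0,\eps]$ and $f=0$ on $[2\eps,1]$. Let $p=(x,0)$ and $q=(y,0)$, fix $K$, and take $L$ large. On $\mathcal M_x\cap\mathcal M_y$, either $T(p,q)$ occurs, or else $p\nlra q$, $F_K(p,q)$ occurs, and $f(\lambda(p,q))=1$. By \eqref{eq:summed} with $g=1$,
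\begin{equation}\label{eq:meso}
\P_L[\mathcal M_x\cap\mathcal M_y]\le(1+\vartheta)\,\P_L[T(p,q)]+o(1)\qquad\text{as }L\to\infty.
\end{equation}
This also holds for $x=y$. By the Cauchy--Schwarz inequality, the average of the left side over $x,y\in B_R$ is at least $b^2$.

We now bound the average of the right side. For a loop $\gamma$, let $\lambda(\gamma)=|\gamma|/N$, and let $\lambda_R(\gamma)$ be the fraction of $B_R\times\T$ that it covers. Translation invariance gives
\[
\E_L\sum_\gamma\lambda_R(\gamma)\lambda(\gamma)=\E_L[\lambda(\gamma(o))]=\E_L\sum_\gamma\lambda(\gamma)^2=\kappa_L(L).
\]
Hence $\E_L\sum_\gamma(\lambda_R(\gamma)-\lambda(\gamma))^2=\kappa_L(R)-\kappa_L(L)$. Since $\sum_\gamma\lambda(\gamma)=1$, the average of $\P_L[T(p',q')]$ over $p',q'\in B_R\times\T$ is
\begin{equation}\label{eq:thin}
\E_L\sum_{\gamma:\,\lambda(\gamma)\le2\eps}\lambda_R(\gamma)^2\le2\big(\kappa_L(R)-\kappa_L(L)\big)+4\eps.
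\end{equation}
To return to equal times, fix $\delta\in(0,\beta)$. The probability that a link touches $y$ during $[0,\delta]$ is at most $2d\Theta\delta$, so
\[
\P_L[T(p,q)]\le2d\Theta\delta+\frac1\delta\int_0^\beta\P_L[T(p,(y,t))]\,dt.
\]
Combining this with \eqref{eq:meso} and \eqref{eq:thin}, we get
\[
\frac{b^2}{1+\vartheta}\le2d\Theta\delta+\frac\beta\delta\Big(2\limsup_{L\to\infty}\big(\kappa_L(R)-\kappa_L(L)\big)+4\eps\Big).
\]
Let $\eps\to0$ and $R\to\infty$, using \eqref{eq:flat}, and then let $\delta\to0$. This gives $b=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We verify \eqref{eq:flat}. Let $\varphi_R(\xi)=R^{-d}\sum_{x\in B_R}e^{i\xi\cdot x}$. By Fourier inversion and Theorem~\ref{thm:IR},
\[
0\le\kappa_L(R)-\kappa_L(L)=\frac1N\sum_{\xi\ne0}|\varphi_R(\xi)|^2\,\widehat\kappa_L(\xi)\le\frac C{N}\sum_{\xi\ne0}\frac{|\varphi_R(\xi)|^2}{|\xi|^2}.
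\]
Since $d\ge3$, the right side converges as $L\to\infty$ to a constant multiple of $\int_{[-\pi,\pi]^d}|\varphi_R(\xi)|^2|\xi|^{-2}\,d\xi$. This integral tends to $0$ as $R\to\infty$ by dominated convergence. Now apply Theorem~\ref{thm:criterion}.
\end{proof}

\section{Building long links from nearest-neighbor links}\label{sec:words}

In this section we prove Lemma~\ref{lem:words}. Part (a) is the usual conjugation by transpositions. In part (b) there are no crosses, and we use the given bar to move strands around. This requires $d\ge2$.

\begin{proof}[Proof of Lemma~\ref{lem:words}]
(a) Let $0=x_0,x_1,\dots,x_r=y$ be a self-avoiding path. Place crosses on $\{x_r,x_{r-1}\},\dots,\{x_2,x_1\}$, then a link of type $\iota$ on $\{x_0,x_1\}$, and then the same crosses in reverse order. The first crosses carry the strand at $y$ to $x_1$ and fix the strand at $0$. The last crosses undo this permutation.

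(b) We add bars one at a time from bottom to top. Just above the bar on $e$, the two sites of $e$ are joined to each other from below. We call this edge the \emph{hole}. Every other site carries a strand coming from the bottom, which we call a \emph{token}.

Suppose that the hole is $\{a,b\}$ and that $a'\ne a$ is a neighbor of $b$. If we add a bar on $\{b,a'\}$, the strand at $a'$ turns down at $b$, passes through the old hole, and continues up at $a$. So the token at $a'$ moves to $a$, the hole becomes $\{b,a'\}$, and no loop is closed. We call this a \emph{move}. It is undone by the move which adds a bar on $\{a,b\}$.

Let $X$ and $Y$ be the tokens that start at $0$ and $y$. The graph $\Z^d$ remains connected after the removal of any two sites. Hence, without displacing $X$ or $Y$, we can move the hole to any edge which avoids their positions. If $X$ is at $a'$ and $a',b,a$ is a self-avoiding path in $\Z^d\setminus\{y\}$, we can therefore bring the hole to $\{a,b\}$ and move $X$ to $a$. By repeating this, we can bring $X$ to any even site other than $y$, while $Y$ stays at $y$.

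Suppose first that $y$ is odd, so that $\iota$ is the bar. Bring $X$ to a neighbor of $y$, add a bar between $X$ and $Y$, and undo all the moves in reverse order. The lower half of the new bar joins the bottom points at $0$ and $y$. The two strands joined by its upper half are carried back to $0$ and $y$. All other tokens, and the hole, return to their initial positions. This is the required pairing.

Suppose next that $y$ is even, so that $\iota$ is the cross. Choose a neighbor $b$ of $y$ and two further neighbors $a,a'$ of $b$. Bring $X$ to $a'$ and then the hole to $\{a,b\}$. The three bars on $\{b,a'\}$, $\{b,y\}$, $\{b,a\}$ move $X$ to $a$, then $Y$ to $a'$, and then $X$ to $y$. They leave the hole at $\{a,b\}$. Undoing the preparatory moves takes $Y$ to $0$ and restores the hole and all tokens other than $X$ and $Y$. The net effect is to exchange $X$ and $Y$, as required.
\end{proof}

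\section{Analysis of the cutoff dynamics}\label{sec:cutoff}

We work in the setting of Section~\ref{sec:switch} and prove the two remaining lemmas.

\subsection{Proof of Lemma~\ref{lem:mixing}}

We condition on $\cG$ throughout. For $v\in A$ set
\[
Y_v:=\1_{s_v=0}-w_v^{-1}\1_{s_v=1}.
\]
Let $\mu$ be the product measure under which $s_v=1$ with probability $w_v/(1+w_v)$. Under $\mu$, the variables $Y_v$ are independent, centered, and bounded by $C$.

\medskip\noindent{\bf Step 1. Few loops use good switches.}
Fix any $s'\in\{0,1\}^A$. At most $N/(kM^d)$ loops of $\omega(s')$ have length $kM^d$ or more. Each slab is met by at most $|U|$ loops, so at most $|U|n/k$ loops meet $k$ or more slabs. By Definition~\ref{def:good}, the number of loops which use a good switch is therefore at most
\begin{equation}\label{eq:few}
m:=(2^d\beta+|U|)\,n/k.
\end{equation}

\medskip\noindent{\bf Step 2. Random marks.}
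Let $a:[0,1]\to[\frac18,\frac34]$ be measurable, and write $a(\gamma)=a(|\gamma|/N)$ for a loop $\gamma$ of $\omega^\sharp(s)$. Given $s$, independently mark each loop $\gamma$ of $\omega^\sharp(s)$ which uses a switch, with probability $a(\gamma)$. Let $\mathcal C$ be the set of wires in marked loops, and let $H$ be the set of good switches whose four wire ends all belong to wires of $\mathcal C$. We claim that
\begin{equation}\label{eq:conc}
\Big|\E_L\Big[\sum_{v\in H}g_vY_v\;\Big|\;\cG\Big]\Big|\le Cn/\sqrt k.
\end{equation}

Call $s$ and $\mathcal C$ \emph{compatible} if no switch pairs a marked wire end with an unmarked one. By Lemma~\ref{lem:law}, the law of $(s,\mathcal C)$ is supported on compatible pairs, where it is proportional to
\begin{equation}\label{eq:weight}
\prod_{v\in A}w_v^{s_v}\prod_{\gamma\text{ marked}}\theta a(\gamma)\prod_{\gamma\text{ unmarked}}\theta(1-a(\gamma)).
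\end{equation}
Here $\gamma$ ranges over the loops of $\omega^\sharp(s)$ which use a switch.

Condition further on $\mathcal C$, which determines $H$, and on $(s_v)_{v\notin H}$. Every value of $(s_v)_{v\in H}$ is then compatible with $\mathcal C$. The collection of loops of $\omega^\sharp(s)$ which use no switch of $H$ does not depend on this value. By \eqref{eq:few} there are at most $m$ other loops, and each contributes a factor between $(8\Theta)^{-1}$ and $8\Theta$ to \eqref{eq:weight}. So the conditional law of $(s_v)_{v\in H}$ has density at most $(8\Theta)^{2m}$ with respect to the corresponding marginal of $\mu$. Let $\overline Z$ be the conditional mean of $Z=\sum_{v\in H}g_vY_v$. By Jensen's inequality and Hoeffding's lemma,
\[
e^{t\overline Z}\le(8\Theta)^{2m}\int e^{tZ}\,d\mu\le(8\Theta)^{2m}e^{Ct^2n}\qquad\text{for all }t\in\R.
\]
Taking $t=\pm k^{-1/2}$ gives $|\overline Z|\le Cn/\sqrt k$, which proves \eqref{eq:conc}.

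\medskip\noindent{\bf Step 3. Averaging over the marks.}
Let $O_v$ be the event that exactly one loop uses $v$. Given $s$, a good switch $v$ belongs to $H$ with probability $a(\lambda_v^\sharp)$ on $O_v$. If two loops $\gamma,\gamma'$ use $v$, this probability is $a(\gamma)a(\gamma')$. Thus \eqref{eq:conc} states that $|\Sigma(a)|\le Cn/\sqrt k$, where
\[
\Sigma(a):=\sum_{v\in G}g_v\,\E_L\Big[Y_v\big(a(\lambda_v^\sharp)\1_{O_v}+a(\gamma)a(\gamma')\1_{O_v^c}\big)\;\Big|\;\cG\Big].
\]
If $a$ takes values in $[\frac14,\frac34]$, the bound applies to both $a$ and $a/2$. The quadratic terms cancel in the combination
\[
4\Sigma(a/2)-\Sigma(a)=\sum_{v\in G}g_v\,\E_L\big[Y_v\,a(\lambda_v^\sharp)\1_{O_v}\;\big|\;\cG\big].
\]
Subtracting the case $a=\frac14$ from the case $a=\frac14+\frac12f$, we obtain
\begin{equation}\label{eq:linear}
\Big|\sum_{v\in G}g_v\,\E_L\big[Y_vf(\lambda_v^\sharp)\1_{O_v}\;\big|\;\cG\big]\Big|\le Cn/\sqrt k.
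\end{equation}

\medskip\noindent{\bf Step 4. Flipping one switch.}
Fix $v\in G$. Let $s^0,s^1$ agree away from $v$, with $s^0_v=0$ and $s^1_v=1$, and set $j=\ell(\omega(s^1))-\ell(\omega(s^0))$. By Lemma~\ref{lem:law}, $\pi(s^1)=w_v\theta^j\pi(s^0)$. The value of $\lambda_v^\sharp$ is the same for $s^0$ and $s^1$. So the pair contributes
\[
\pi(s^0)f(\lambda_v^\sharp)\big(\1_{O_v}(s^0)-\theta^j\1_{O_v}(s^1)\big)
\]
to the conditional expectation in \eqref{eq:linear}. Note that $w_v$ has cancelled. There are three cases.
\begin{itemize}
\item If $\omega(s^0)\in S_v$, the flip splits one loop in two, and the bracket equals $1$.
\item If $\omega(s^0)\in D_v$, the flip merges two loops, so $j=-1$ and the bracket equals $-\theta^{-1}$.
\item Otherwise one loop uses $v$ in both states, so $j=0$ and the bracket equals $0$.
\end{itemize}
Here we used that no link touches $\{v,v+y\}$ during $[0,t_v]$, so that a long link has the same effect at time $t_v$ as at time $0$. Therefore
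\[
\E_L\big[Y_vf(\lambda_v^\sharp)\1_{O_v}\;\big|\;\cG\big]=\theta^{-1}\,\E_L\big[\1_{s_v=0}\,f(\lambda_v^\sharp)(\theta\1_{S_v}-\1_{D_v})\;\big|\;\cG\big].
\]
Inserting this in \eqref{eq:linear} and taking expectations proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:cutoff}}

Let $V_v=(U+v)\times\T$, and let $K_0=\beta|U|$ be its total length. Fix $k$ and $K>K_0$, and take $M$ so large that $K+K_0<kM^d$. Let $J_v$ be the event that some trajectory of $\omega$ of duration $K$, started in $V_v$, reaches $V_{v'}$ for some other $v'\in W$. By Lemma~\ref{lem:speed},
\begin{equation}\label{eq:J}
\lim_{M\to\infty}\limsup_{L\to\infty}\max_{v\in W}\P_L[J_v]=0.
\end{equation}
On $\mathcal E_v$, the \emph{pieces} are the two arcs obtained by cutting $\gamma(p_v)\cup\gamma(q_v)$ at $p_v$ and $q_v$. Let $\omega^v$ be $\omega$ with the switch at $v$ put in state $1$. Every loop of $\omega$ or $\omega^v$ which uses $v$ coincides outside $V_v$ with one of the pieces or with their union. We consider the two ways in which $\mathcal E_v$ can occur.

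\medskip\noindent{\bf Case 1. The switch is good and $F_K(p_v,q_v)$ fails.}
One of the pieces has length at most $K$. On $D_v$, this piece is a loop of $\omega$ which uses $v$. On $S_v$, it coincides outside $V_v$ with a loop of $\omega^v$ which uses $v$. In both cases the loop has length at most $K+K_0$. Unless $J_v$ occurs, it meets no slab other than that of $v$, so it is short. This is impossible because $v$ is good. Hence $J_v$ occurs.

\medskip\noindent{\bf Case 2. The switch is not good and $F_K(p_v,q_v)$ occurs.}
For some $s'$, a short loop $\gamma$ of $\omega(s')$ uses $v$. Suppose that $|\gamma|\le K-K_0$ and that $\gamma$ meets no slab other than that of $v$. Then $\gamma$ is a loop of $\omega$ or of $\omega^v$. So one of the pieces has length at most $K$, which contradicts $F_K(p_v,q_v)$. It follows that the $\cG$-measurable event
\[
\mathcal B_v:=\left\{\begin{array}{c}v\in A\text{ and, for some $s'$, a short loop of $\omega(s')$ uses $v$ and}\\ \text{either is longer than $K-K_0$ or meets a second slab}\end{array}\right\}
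\]
occurs.

On $\mathcal B_v$, choose such a pair $(s',\gamma)$ in a $\cG$-measurable way. Changing one coordinate of $s$ changes $\pi(s)$ by a factor between $c$ and $C$. The loop $\gamma$ meets fewer than $k$ slabs. Hence, with conditional probability at least $c^k$, the true states agree with $s'$ at all of these slabs, and then $\gamma$ is a loop of $\omega$. If its length is at most $K-K_0$, then it meets a second slab and $J_v$ occurs. Thus
\begin{equation}\label{eq:bad}
c^k\,\P_L[\mathcal B_v]\le\P_L[J_v]+\P_L\big[\text{some loop meeting $V_v$ has length in }(K-K_0,\,kM^d)\big].
\end{equation}
The last probability does not depend on $v$, and the event is quasi-local. Its limit as $L\to\infty$ is at most
\[
\psi(K):=\P\big[\text{some finite loop meeting $U\times\T$ is longer than }K-K_0\big].
\]
Almost surely only finitely many loops meet $U\times\T$, so $\psi(K)\to0$ as $K\to\infty$.

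\medskip
The two cases give $\P_L[\mathcal E_v]\le\P_L[J_v]+\P_L[\mathcal B_v]$. By \eqref{eq:J} and \eqref{eq:bad},
\[
\limsup_{M\to\infty}\limsup_{L\to\infty}\max_{v\in W}\P_L[\mathcal E_v]\le c^{-k}\psi(K),
\]
and the right side tends to $0$ as $K\to\infty$.\qed

\end{document}
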